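# Faltings heights of Friedberg–Jacquet cycles and exterior square $L$-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact unitary Shimura variety of signature $(2a,2b)$ contains cycles of half its dimension, attached to $U(a,b)\times U(a,b)$. We show that their Faltings heights are logarithmic derivatives at $s=1$ of twisted exterior square $L$-functions of cusp forms on $\mathrm{GL}_{2n}$, where $n=a+b$. This is a non-Artin Colmez formula in arbitrary rank and signature. It holds for Hecke correspondences which are elliptic at one place, modulo logarithms of primes, and with an additive constant depending only on $n$.

## 1. Introduction

### 1.1. Subleading terms

The averaged Colmez formula [AGHM, YZ] expresses logarithmic derivatives of quadratic Artin $L$-functions as Faltings heights. In Chen's co-rank $1$ arithmetic Siegel–Weil formula [Ch], such heights occur at the CM points where special cycles meet. Together with Archimedean and vertical terms, they add up to the derivative of an Eisenstein series.

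Chen–Lu–Zhang [CLZ] conjecture that heights also compute subleading terms of $L$-functions of cusp forms. Their conjecture concerns the diagonal in the square of a Shimura variety, and the adjoint $L$-function. They propose to differentiate a relative trace formula, carry this out for $U(1,1)$ under additional assumptions, and suggest that other cycles should give other $L$-functions. Wang [Wa] proves a function field analogue for the diagonal.

We prove a formula of the suggested kind over number fields, in every rank, for the exterior square.

### 1.2. Results

Fix a CM extension $E/F$ with quadratic character $\eta$, and put $r=[F:\mathbb Q]$. Let $W_1,W_2$ be Hermitian spaces of dimension $n\ge2$, with the same signature $(a_v,b_v)$ at each real place $v$. We assume that they are definite at some real place and indefinite at another. Set
$$G=U(W_1\oplus W_2),\qquad H=U(W_1)\times U(W_2).$$
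At neat level $K$ we obtain a smooth projective Shimura variety $X$ of dimension $d=4\sum_v a_vb_v$ over a number field $E'$. The group $H$ gives a cycle $Z$ of dimension $d/2$, the *Friedberg–Jacquet cycle*.

Give $X$ the Kähler–Einstein metric of Ricci curvature $-2n$, and let $\widehat K_X$ be the metrized canonical bundle. A hat on a cycle means that it carries the Green current with harmonic curvature and no harmonic part. For a Hecke operator $f$ with coefficients in $\overline{\mathbb Q}$, put
$$h(f)=\frac1{[E':\mathbb Q]}\,\widehat{\deg}\big(\widehat Z\cdot\widehat{fZ}\cdot\widehat c_1(\widehat K_X)\big).$$
We write $\equiv$ for equality modulo $\sum_p\overline{\mathbb Q}\log p$. The class of $h(f)$ requires no choice of integral model.

Let $p_0$ be the orthogonal projection onto $W_2$. For $\gamma\in G$, set $p=\gamma p_0\gamma^{-1}$ and $Y=p_0p|_{W_2}$. The characteristic polynomial $\chi(\gamma)$ of $Y$ depends only on $H\gamma H$. It lies in the affine space $\mathcal A$ of monic polynomials of degree $n$ over $F$. We call $Q\in\mathcal A$, and the elements above it, *regular* if $Q$ is separable and $Q(0)Q(1)\ne0$.

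A finite place is *good* if it is unramified in $E$ and both $W_i$ have self-dual lattices there. We call $f=\otimes f_v$ *elliptic* if the following hold for a finite set $S$.

1. Each $v\notin S$ is good, $K_v$ is the stabilizer of the sum of two such lattices, and $f_v$ is the unit.
2. At nonsplit $v\in S$, the function $f_v$ has regular support.
3. At some split $v_0\in S$, it is supported over irreducible polynomials.

Let $\mathbb T$ be the spherical Hecke algebra over $\overline{\mathbb Q}$ at the split places outside $S$.

For the introduction, $\tau$ denotes a cuspidal representation of $\mathrm{GL}_{2n}(\mathbb A_F)$, unramified outside $S$, with the infinitesimal character of the trivial representation. We assume that $\tau$ is symplectic, meaning that $L(s,\tau,\wedge^2)$ has a pole at $s=1$. Let $Z_\tau$ be the component of the cohomology class of $Z$ on which $\mathbb T$ acts as on $\tau$. Put
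$$L(s,\tau,\wedge_0^2\otimes\eta)=\frac{L^S(s,\tau,\wedge^2\otimes\eta)}{L^S(s,\eta)},\qquad
\mathfrak h(\tau)=\frac1r\,\frac{L'}{L}(1,\tau,\wedge^2_0\otimes\eta)+c_n .$$
The constant $c_n$ depends only on $n$ and is defined in (6.2).

**Theorem A.** *Let $f$ be elliptic, and suppose $(Z\cdot fZ_\tau)\neq0$. There is $t\in\mathbb T$, acting on $H^*(X)$ as the projector onto the $\tau$-eigenspace, such that for every $t'\in\mathbb T$*
$$h(t'tf)\equiv\frac d{n-1}\,(Z\cdot t'fZ_\tau)\,\mathfrak h(\tau).$$

Under one more local condition, no projector is needed.

**Theorem B.** *Let $f$ be elliptic, and suppose $f_{v_1}$ is a cusp form on $G(F_{v_1})$ for a second split place $v_1$. Then*
$$(Z\cdot fZ)=\sum_\tau (Z\cdot fZ_\tau),\qquad h(f)\equiv\frac d{n-1}\sum_\tau (Z\cdot fZ_\tau)\,\mathfrak h(\tau).$$
*The sums run over the finitely many $\tau$, up to twist by $\eta$, with $(Z\cdot fZ_\tau)\ne0$.*

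The hypothesis of Theorem A can be met.

**Proposition C.** *For any $W_1,W_2$ as above, there exist $K$, $\tau$ and an elliptic $f$ with $(Z\cdot fZ_\tau)\ne0$.*

*Suppose moreover that all nonsplit finite places are good. Let $\tau$ be unramified at those places and supercuspidal at some split place. Then such $K$ and $f$ exist for $\tau$ if and only if $L(\frac12,\tau)L(\frac12,\tau\otimes\eta)\neq0$.*

We do not determine the coefficients of $\log p$, and we do not evaluate $c_n$ in closed form. The precision in the first respect is that of Gross's proof of the Chowla–Selberg formula [Gr].

### 1.3. Strategy

For elliptic $f$, the cycles $Z$ and $fZ$ meet transversally in CM points. Their heights give terms $L'/L(1,\eta_Q)$, where $\eta_Q$ is the character of $E\cdot L$ over $L=F[y]/Q$. The same terms occur in the derivative of a relative trace formula on $\mathrm{GL}_{2n}$, built from the Bump–Friedberg integral [BF].

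That trace formula, its comparison with unitary periods, and the fundamental lemma are due to Leslie–Xiao–Zhang [LXZ]. The prototype for inserting an Eisenstein series is Zagier's [Za]. We differentiate in the exterior square variable.

The main new step is Archimedean. The derivative of the orbital integrals must be matched with the Green current of $Z$. We compute neither. Instead we regard both as compactly supported measures on $\mathcal A(F\otimes\mathbb R)$ and compare their moments against multivariable Jacobi polynomials.

### 1.4. Outline

Part 1 splits $h(f)$ into CM heights and a Green integral. Part 2 compares orbital integrals at each place. Part 3 differentiates the trace formula and proves the theorems. Appendix A treats multipliers and isolates $\tau$ by the method of [BLZZ]; its notation is used throughout. We put
$$\theta=\frac d{(n-1)r}.$$

# Part 1. Global cycles

## 2. Intersection numbers

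For $\sigma:E'\to\mathbb C$, the pair $(X_\sigma,Z_\sigma)$ with its Hecke action is attached to spaces $W_i^\sigma$. These agree with $W_i$ at finite places and have permuted signatures [MS]. We write $\mathrm{avg}_\sigma$ for the average over $\sigma$. Thus $\mathrm{avg}_\sigma\,a_vb_v=d/4r$ for each $v$. Let $\mathcal D_H\subset\mathcal D$ be the symmetric domains. Our metric on $\mathcal D$ is the one given by the trace form on the Lie algebra.

### 2.1. Orbits

For regular $Q$, put $L=F[y]/Q$ and $M=L\otimes E$. For $\xi\in L^\times$, let $M_\xi$ be $M$ with the form $\mathrm{tr}_{M/E}(\xi x\bar x')$.

**Lemma 2.1.** *Over $F$ or any $F_v$, the double cosets above $Q$ correspond to the classes $\xi\in L^\times/N M^\times$ with*
$$M_\xi\cong M_{\xi y}\cong W_2,\qquad M_{\xi y(1-y)}\cong W_1 .$$
*The stabilizer is the norm one torus $M^1$. If $Q\in\mathcal A(F)$ is irreducible over $E$, then rational and adelic double cosets above $Q$ are in bijection.*

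*Proof.* The operator $Y$ makes $W_2$ a Hermitian line over $M$. The block $u=(1-p_0)p|_{W_2}$ satisfies $u^*u=Y-Y^2$, and $(Y,u)$ determines $p$. The map from $W_2$ onto the image of $p$ scales the form by $y$. This gives the first two claims.

For an adelic class, $N_{L/F}\xi_v$ agrees modulo norms from $E$ with a fixed global ratio of discriminants. Hence $\prod_v\eta_Q(\xi_v)=1$. Since $M$ is a field, class field theory gives a unique global class. ∎

We call $Q$ *compact* if its roots at all real places lie in $(0,1)$. We then write them as $y_i=\cos^2\vartheta_i$.

**Lemma 2.2.** *For regular $\gamma\in G(F\otimes\mathbb R)$, the set $\mathcal D_H\cap\gamma\mathcal D_H$ is one transversal point if $\chi(\gamma)$ is compact, and is empty otherwise.*

*Proof.* Work at one real place. A common point is a maximal negative subspace stable under $p_0$ and $p$. Under these two operators, $W_1\oplus W_2$ is a sum of non-isomorphic irreducible planes, one for each root. A plane is definite exactly when its root lies in $(0,1)$. So a common point exists exactly when all planes are definite, and it is the sum of the $b_v$ negative ones.

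The tangent space there is a sum of spaces $\mathrm{Hom}(\mathbb C^2,\mathbb C^2)$, indexed by a positive plane $i$ and a negative plane $j$. Each is an orthogonal sum of two planes. In these, the two subdomains cut out lines meeting at the angles $\vartheta_i\pm\vartheta_j$, which are nonzero modulo $\pi$. ∎

For elliptic $f$, let $N(Q,f)$ be the weighted number of points of $Z\cdot fZ$ with invariant $Q$. By the two lemmas, each of the $\prod_v\binom n{b_v}$ choices of negative planes contributes equally to it.

### 2.2. Green currents

Let $\mathsf L$, $\Lambda$ and $\square$ be the Lefschetz operator, its adjoint, and the Hodge Laplacian. We take $\square^{-1}$ to vanish on harmonic forms. With $dd^c=\frac i{2\pi}\partial\bar\partial$, the Kähler identities give $g_Z=4\pi\Lambda\square^{-1}\delta_Z$. The form $c_1(\widehat K_X)$ is $n/\pi$ times the Kähler form.

The star product [GS] has two terms. One pairs $g_{fZ}$ with a harmonic form, and vanishes. The other gives
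$$h(f)\equiv h_{\widehat K_X}(Z\cdot fZ)+\mathrm{Int}_\infty(f),\qquad
\mathrm{Int}_\infty(f)=2n\,\mathrm{avg}_\sigma\int_{fZ_\sigma}\mathsf L\Lambda\square^{-1}\delta_Z. \tag{2.1}$$

The restriction to $fZ$ is justified as follows. The wave front set of $g_Z$ is conormal to the branches of $Z$. It differs from a Green form of logarithmic type by $\partial u+\bar\partial u'$, with $u,u'$ having the same property. Such currents restrict to transversal cycles.

The smoothing operators $\beta_\varepsilon$ of Appendix A tend to $1$ and are bounded as pseudodifferential operators of order $0$. Therefore
$$\mathrm{Int}_\infty(f)=\lim_{\varepsilon\to0}\,2n\,\mathrm{avg}_\sigma\int_{fZ_\sigma}\beta_\varepsilon\,\mathsf L\Lambda\square^{-1}\delta_Z. \tag{2.2}$$

### 2.3. Heights

Let $\Phi$ be a CM type of a CM field $M$, and let $\varphi\in\Phi$. Let $\omega_\varphi$ be the $\varphi$-eigenline of invariant differentials on an abelian variety $A_\Phi$ of this type. Metrize it by the de Rham pairing of a polarization.

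We use two results. By Colmez [Co, Théorème 0.3], there is a conjugation-invariant $\mathbb Q$-linear functional $\mathrm{ht}$ on odd locally constant functions on $\mathrm{Gal}(\mathbb Q^{\rm cm}/\mathbb Q)$ such that the height of $\omega_\varphi$ is $\equiv\mathrm{ht}\big(\sigma\mapsto 1_\Phi(\sigma\varphi)-\frac12\big)$.

Put $\epsilon_\varphi(\sigma)=1_{\sigma\varphi=\varphi}-1_{\sigma\varphi=\bar\varphi}$. If $L$ is the totally real subfield of $M$, the averaged Colmez formula [AGHM, YZ] gives
$$\mathrm{ht}(\epsilon_\varphi)\equiv-\frac1{[L:\mathbb Q]}\frac{L'}L(0,\eta_{M/L}). \tag{2.3}$$

**Proposition 2.3.** *Let $\gamma_0$ be Euler's constant. For elliptic $f$,*
$$h_{\widehat K_X}(Z\cdot fZ)\equiv\theta\sum_QN(Q,f)\Big(\frac{L'}L(1,\eta_Q)-\frac{L'}L(1,\eta)-(n-1)r(\gamma_0+\log2\pi)\Big).$$

*Proof.* Heights for $\widehat K_X$ are unchanged under finite étale maps over $\overline{\mathbb Q}$. We may therefore compute on the PEL variety with the same adjoint datum.

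A point with invariant $Q$ gives an abelian variety isogenous to $A_\Phi^2$, where $\Phi$ records the signs of the planes. Kodaira–Spencer identifies $K_X$ there with $\bigotimes(\omega_\varphi\otimes\omega_{\bar\varphi'})^{\otimes4}$. Here $\varphi\in\Phi$ and $\varphi'\notin\Phi$ lie over the same element of a fixed CM type of $E$. This is an isometry up to a power of $\sqrt2$.

Let $\Phi$ be uniformly distributed among the types of the given signature, and put $m(\varphi)=1_\Phi(\varphi)-\mathbb E\,1_\Phi(\varphi)$. The height of the point is
$$\equiv 4n\,\mathrm{ht}\Big(\sigma\mapsto\sum_\varphi m(\varphi)m(\sigma\varphi)\Big),$$
where $\varphi$ runs over the $nr$ embeddings above the fixed type of $E$. We average over $\Phi$, as in [YY]. For $\varphi$ above $v$,
$$\mathbb E\,m(\varphi)m(\sigma\varphi)=\frac{a_vb_v}{n(n-1)}\Big(\epsilon_\varphi(\sigma)-\frac1n\epsilon_{\varphi|E}(\sigma)\Big).$$
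By (2.3), the mean height is $\equiv-\theta\big(\frac{L'}L(0,\eta_Q)-\frac{L'}L(0,\eta)\big)$. Now apply the functional equations. ∎

# Part 2. Local comparison

## 3. Non-Archimedean

### 3.1. Orbital integrals

On the unitary side, push $f_v$ to $G/H$ and then to $\mathcal A(F_v)$, as a measure. Let $O_v(Q,f_v)$ be its density at regular $Q$.

Put $G'=\mathrm{GL}_{2n}$ and $H'=\mathrm{GL}_n\times\mathrm{GL}_n$. Identify $G'/H'$ with the idempotents $p=\gamma p_0\gamma^{-1}$, where $p_0=\mathrm{diag}(0,1_n)$. Write $(B,Y)$ for the two lower blocks of $p$, and define $\chi$ as before. For a row vector $e$, put
$$\Delta=\Delta(Y,e)=\det(e,eY,\dots,eY^{n-1}).$$
The group $H'$ acts by $(p,e)h=(h^{-1}ph,eh_2)$. This action is simply transitive on the pairs with $\Delta\neq0$ above a regular $Q$, and $dp\,de=|\Delta|\,dh\,dQ$ up to a constant.

A *test datum* $\phi$ is a finite sum of tensors $f'\otimes\Phi$ of test functions on $G'(F_v)$ and $F_v^n$. Let $\phi^\flat(p,e)$ be its integral over $H'$ on the right. At any place, define
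$$O'_v(Q,\phi,s)=\int_{H'(F_v)}\big(\phi^\flat\cdot\eta(\Delta\det B)|\Delta|^s\big)\big((p,e)h\big)\,dh .$$
This is the density of $\chi_*\big(\phi^\flat\,\eta(\Delta\det B)|\Delta|^{s-1}\big)$.

The stabilizer of $p$ is $L^\times$, so $O'_v$ is a Tate integral for $\eta_Q$. It is holomorphic for $\operatorname{Re}s>0$. At a finite place it lies in $\overline{\mathbb Q}(q_v^{-s})$ when $\phi$ has algebraic values.

At a good place, the *basic* datum is the characteristic function of the integral points. Suppose $Q$ has regular reduction. With suitable measures, the basic datum gives $O'_v=L_v(s,\eta_Q)$. Counting points over the residue field shows that the unit $f_v$ gives $O_v=L_v(1,\eta_Q)$, up to a constant which we normalize to be $1$.

### 3.2. Matching

**Proposition 3.1.** *For elliptic $f$ there is an algebraic datum $\phi=\otimes_{v<\infty}\phi_v$, basic outside $S$ and supported over irreducible polynomials at $v_0$, such that $O'_v(Q,\phi_v,1)=O_v(Q,f_v)$ for all $v$ and all regular $Q$. For $t\in\mathbb T$, the datum $t\phi$ matches $tf$ in the same sense.*

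*Proof.* At split places $G=G'$, and we take $f_v\otimes\Phi$ with $\int\Phi$ normalized. At nonsplit $v\in S$, the function $O_v(\cdot,f_v)$ is locally constant with compact support in the regular set. It comes from a datum supported on the open set where $Q$ is regular and $\Delta\ne0$.

What remains is the fundamental lemma of [LXZ] at a good inert place. We prove it in our normalization, by the method of Beuzart-Plessis [BP]. Let $\mathcal O\subset\mathcal O_E$ be the local rings of integers.

*Step 1: a refined statement.* For $l\in\{m-1,m\}$, consider Haar measure on the following two sets.

- Pairs $(U,x)\in M_{m\times l}(\mathcal O_E)\times\mathcal O_E^m$. Put $Y=UU^*$ and $a=x^*x$.
- Tuples $(R,C,e,e^*)\in M_{m\times l}(\mathcal O)\times M_{l\times m}(\mathcal O)\times\mathcal O^m\times\mathcal O^m$. Put $Y=RC$ and $a=ee^*$.

Multiply the second measure by $\eta(\Delta(Y,e))$, and also by $\eta(\det R)$ if $l=m$. Push both forward by the characteristic polynomials of $Y$ and of $Y+xx^*$, respectively $Y+e^*e$. We claim that the results are proportional. We induct on $m+l$, the case $m=l=0$ being trivial.

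Suppose first that $a$ is a unit. Conjugating by integral matrices, we move the vectors onto the last coordinate axis. The invariants become $a$ and the characteristic polynomials of $Y$ and of its upper left block.

Delete the last row $x'$ of $U$, the last row $e'$ of $R$, and the last column $e'^*$ of $C$, obtaining $U',R',C'$. The two polynomials are equivalent to the invariants of $(U'^*,x'^*)$, respectively $(C',R',e',e'^*)$. These are data of size $(l,m-1)$. The signs agree, because
$$\Delta(RC,e_m)\det R=\Delta(C'R',e')\quad(l=m),$$
$$\Delta(RC,e_m)=\pm\Delta(C'R',e')\det C'\quad(l=m-1).$$
So the claim holds where $a$ is a unit.

Now disintegrate over the characteristic polynomial of $Y$. Above a separable polynomial, both measures are Jacquet–Rallis orbital integrals of a function of $Y$ times the characteristic function of a self-dual lattice.

By [Zh] and [BP], orbital integrals on the two sides span the same space when both Hermitian spaces are allowed. Moreover, the Weil representations in the vector variables induce the same action of $\mathrm{SL}_2(F_v)$ on this space. Upper unipotent matrices act through additive characters of $a$.

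The difference of our two measures is fixed by $\mathrm{SL}_2(\mathcal O)$. It is supported where $a$ lies in the maximal ideal $\mathfrak p$, so it is also fixed by upper unipotents with entry in $\mathfrak p^{-1}$. These generate $\mathrm{SL}_2(F_v)$. Hence the difference is supported on $a=0$, and vanishes.

*Step 2: lattices.* Take $l=m$. Up to constants, $UU^*$ and $RC$ have densities
$$\mathcal F(Y)=\#\{\text{lattices containing }\mathcal O_E^m\text{, self-dual for the form }Y\},$$
$$\mathcal F'(Y)=\sum_{Y\mathcal O^m\subset\mathfrak l\subset\mathcal O^m}(-1)^{\mathrm{length}(\mathcal O^m/\mathfrak l)}.$$
By Step 1 their Jacquet–Rallis orbital integrals are proportional. They are equal, since both are $1$ at an integral point which is regular modulo $\mathfrak p$ and has $Y$ invertible.

These orbital integrals are sums over $Y$-stable lattices. They therefore factor over the local factors of $\mathcal O[Y]$. In each factor, $Y$ or $1-Y$ is a unit. It follows that $\mathcal F(Y)\mathcal F(1-Y)$ matches $\mathcal F'(Y)\mathcal F'(1-Y)$.

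*Step 3: the groups.* For integral $\gamma$ on either side,
$$Y=\gamma_{22}(\gamma^{-1})_{22},\qquad 1-Y=\gamma_{21}(\gamma^{-1})_{12}.$$
On $G'$ we also have $\eta(\det B)=\eta(\det\gamma_{22})\eta(\det\gamma_{21})$, by Jacobi's identity for complementary minors. So the two products in Step 2 are, up to constants, the densities of $Y$ for the unit elements.

Pushing forward to $\mathcal A$ shows that $O_v$ and $O'_v(\cdot,1)$ are proportional. They agree at any $Q$ with irreducible reduction. ∎

### 3.3. Supercuspidal representations

Compare [Xu] for the next lemma in the case of twisted linear periods.

**Lemma 3.2.** *Let $v$ be split. Let $\pi$ be a supercuspidal representation of $G'(F_v)$ with an $H'$-invariant linear form $b\neq0$.*

1. *Some cusp form $f_v$ has $O_v(\cdot,f_v)\ne0$.*
2. *The distribution $\Theta(f)=\sum_Wb(\pi(f)W)\overline{b(W)}$, summed over an orthonormal basis, is nonzero on some $f$ supported over irreducible polynomials.*

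*Both functions may be taken with algebraic values.*

*Proof.* Let $\bar H'$ be $H'$ modulo the centre of $G'$. By uniqueness of $b$ [JR] and Schur orthogonality, $\int_{\bar H'}\langle\pi(h)W,W'\rangle\,dh$ is a nonzero multiple of $b(W)\overline{b(W')}$. Choose $W$ with $b(W)\ne0$, and put
$$\Psi(\gamma p_0\gamma^{-1})=\int_{\bar H'}\langle\pi(\gamma h)W,W\rangle\,dh .$$
This function has compact support, and $\Psi(p_0)\neq0$. It is the push-forward of a cusp form, namely the matrix coefficient truncated by the valuation of the determinant.

The critical points of $\operatorname{tr}Y$ are the idempotents commuting with $p_0$. Only $p_0$ has critical value $n$, and it is nondegenerate. Stationary phase gives $(\operatorname{tr}Y)_*\Psi\ne0$, which proves (1).

Suppose $Q$ is regular and reducible. Then $p$ and $p_0$ lie in the Levi subalgebra of a maximal parabolic, with unipotent radical $N$ say. Conjugation maps $N\cap H'$ isomorphically onto the $N$-orbit of $p$. All translates of $\Psi$ integrate to zero on this orbit, by cuspidality. So the orbital integrals of $\Psi$ are supported on irreducible $Q$.

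For $f$ supported over irreducible polynomials, $\Theta(f)$ is a nonzero multiple of
$$\int_{G'} f(\gamma)\int_{\bar H'}\Psi(h\gamma p_0\gamma^{-1}h^{-1})\,dh\,d\gamma .$$
This gives (2). The last sentence follows by linearity. ∎

## 4. Archimedean

We treat all real places together, taking products or sums over them without comment.

### 4.1. Moments

Put $D=\prod_{i<j}(y_i-y_j)^2$. Let $\varpi$ be the probability measure on compact polynomials which is proportional to $|D|\,dy$. We write $\varpi(Q)$ for its density on $\mathcal A(F\otimes\mathbb R)$. Put
$$\mathcal V=\sum_{i<j}\Big(\frac1{\sin^2(\vartheta_i-\vartheta_j)}+\frac1{\sin^2(\vartheta_i+\vartheta_j)}\Big)=\sum_{i<j}\frac{2(y_i+y_j-2y_iy_j)}{(y_i-y_j)^2}.$$

For a partition $\lambda$ at each place, let $P^{s,u}_\lambda$ be the symmetric Jacobi polynomial with leading term $y^\lambda$ for the weight $|D|^s\prod_i(y_i(1-y_i))^u$ on $[0,1]^{nr}$. Write $P_\lambda^s=P_\lambda^{s,0}$ and $P_\lambda=P^1_\lambda$.

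The *moments* of a measure are its integrals against the $P_\lambda$. They determine a compactly supported measure on $\mathcal A(F\otimes\mathbb R)$, by Stone–Weierstrass.

We identify $x\in\mathbb C^n$ with the infinitesimal character $(x,-x)$ of $\mathfrak{gl}_{2n}$. Put $\rho_s=(\frac12+s(n-i))_i$, so that $\rho_1=\rho$. We abbreviate
$$c_\lambda=c(\lambda+\rho),\qquad v_\lambda=\int P_\lambda\mathcal V\,d\varpi,\qquad \dot\mu=\frac d{ds}\Big|_{s=1}\mu(\rho_s).$$

We use the following theorem of Oblomkov [Ob].

> Where $\Delta\det B\neq0$, the function $\Delta^{s-1}(\det B)^uP^{s,u}_\lambda$ on $G'/H'$ is an eigenfunction of $\mathcal Z$, with infinitesimal character $\lambda+\rho_s+(u,\dots,u)$.

For integers $s\geq1$ and $u\ge0$, these are the equivariant matrix coefficients of finite-dimensional representations. Their Schur orthogonality on $U(2n)/U(n)^2$ gives the weight above. The general case follows by rationality in $(s,u)$. In particular, the $P_\lambda$ are the zonal spherical functions.

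**Lemma 4.1.** *We have $v_0=\dot c$, and $c_\lambda\int P_\lambda\log|D|\,d\varpi=-2v_\lambda$ for $\lambda\neq0$.*

*Proof.* The radial Casimir operator is
$$\Omega=-2|D|^{-1}\sum_i\partial_i\,|D|\,y_i(1-y_i)\,\partial_i,$$
and $\Omega P_\lambda=c_\lambda P_\lambda$. Use the identity $\sum_{\rm cyc}\frac{y_i(1-y_i)}{(y_i-y_j)(y_i-y_k)}=-1$ for three distinct indices. Direct differentiation then gives
$$\Omega\log|D|=\tfrac23rn(n-1)(4n+1)-2\mathcal V=2\dot c-2\mathcal V.$$
Integrate against $P_\lambda\,d\varpi$. There are no boundary terms, since $D$ vanishes to second order on the diagonals. ∎

### 4.2. The general linear side

Consider the measure on $K'=O(2n)^r$, with values in Schwartz functions of $e$, given by
$$\kappa=\Delta(Y,e)\det(B)\exp(-\pi|e|^2)\,dk .$$
It is $K'$-finite.

On $K'$, the matrix $Y$ is symmetric and $(\det B)^2=\prod y_i(1-y_i)$. Its eigenvalues have density proportional to $|D|^{1/2}\prod(y_i(1-y_i))^{-1/2}$. In an orthonormal eigenbasis, $|\Delta|=|D|^{1/2}\prod|e_i|$. Hence
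$$\chi_*\big(\kappa\,\eta(\Delta\det B)|\Delta|^{s-1}\big)=C_\infty\,\Gamma_{\mathbb R}(s+1)^{nr}\,|D|^{(s-1)/2}\,\varpi \tag{4.1}$$
with $C_\infty>0$. For $\mu\in\mathcal P$, define
$$O'_\infty(Q,\mu,s)=C_\infty^{-1}\Gamma_{\mathbb R}(s+1)^{-nr}\,O'(Q,\mu\star\kappa,s).$$

**Proposition 4.2.** *For regular $Q$,*
$$O'_\infty(Q,\mu,1)=\mu(\rho)\varpi(Q),\qquad \frac{d}{ds}\Big|_{s=1}O'_\infty(Q,\mu,s)=\tfrac12\mu(\rho)\log|D|\,\varpi(Q)+R(\mu)(Q).$$
*Here $R(\mu)$ is the compactly supported measure whose moments are $\dot\mu$ for $\lambda=0$, and*
$$\frac{\mu(\lambda+\rho)-\mu(\rho)}{c_\lambda}\,v_\lambda\qquad\text{for }\lambda\ne0 .$$
*Moreover $R(\beta_\varepsilon)(Q)\to0$ as $\varepsilon\to0$.*

*Proof.* For large real $s$ and $u$, the function $\eta(\Delta\det B)|\Delta|^{s-1}|\det B|^uP_\lambda^{s,u}$ is differentiable to high order. It is therefore an eigenfunction on the whole group, and Lemma A.1(3) applies. Continue the resulting identity analytically to $u=0$ and $s\geq1$. By (4.1) we obtain
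$$\int P^s_\lambda\,O'_\infty(Q,\mu,s)\,dQ=\mu(\lambda+\rho_s)\int P_\lambda^s\,|D|^{(s-1)/2}\,d\varpi. \tag{4.2}$$
At $s=1$ the right side is $\mu(\rho)$ for $\lambda=0$ and zero otherwise. This proves the first formula.

Let $\lambda\ne0$, and put $\ell_\lambda=\int P_\lambda\log|D|\,d\varpi$. Differentiating the orthogonality relation $\int P^s_\lambda|D|^{s-1}d\varpi=0$ gives $\int\partial_sP_\lambda^s|_{s=1}\,d\varpi=-\ell_\lambda$.

Now differentiate (4.2) at $s=1$ from the right. This is allowed because $\log|\Delta|$ is locally integrable. The derivative of $O'_\infty$ has $\lambda$-th moment
$$\big(\mu(\rho)-\tfrac12\mu(\lambda+\rho)\big)\ell_\lambda,$$
and zeroth moment $\dot\mu+\frac12\mu(\rho)\int\log|D|\,d\varpi$. Lemma 4.1 gives the stated moments of $R(\mu)$. Equalities of measures are pointwise on the regular set, where all densities are continuous.

For the last claim, note that $\beta_\varepsilon\star\kappa\to\kappa$ as distributions, with fixed $K'$-types and supports shrinking to $K'$. In Cartan coordinates $\exp(x)k$, these are finite sums $\sum_j u_{j,\varepsilon}(x)\psi_j(k)$ with fixed smooth $\psi_j$.

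After integration in $e$, the weight and its $s$-derivative are smooth on the regular set. For small $x$, the map $k\mapsto\chi(\exp(x)k)$ is a proper submersion near the fibre over $Q$. So the density at $Q$ pairs $u_{j,\varepsilon}$ with a smooth function of $x$. It converges to the density given by (4.1), together with its $s$-derivative. ∎

### 4.3. The unitary side

Fix $\sigma$. Let $\mathcal C$ be the double complex of $H(\mathbb R)$-invariant currents on $\mathcal D$ supported on $\mathcal D_H$. Let $\delta\in\mathcal C$ be the current of integration. By Kuga's lemma, $c$ acts on $\mathcal C$ as $-\square$.

Let $u\in\mathcal C$ have bidegree $(d/2,d/2)$, and let $\nu\in\mathcal P$. Then $\nu\star u$ is a smooth form with compact support modulo $H(\mathbb R)$. Evaluating $\gamma^*(\nu\star u)$ on the unit volume element of $\mathcal D_H$ at the base point gives a function of $\gamma\in H(\mathbb R)\backslash G(\mathbb R)$. Let $O^\sigma(\nu\star u)$ be its push-forward under $\chi$.

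By Lemma A.1(3), its $\lambda$-th moment is $\nu(\lambda+\rho)$ times a number depending only on $u$ and $\lambda$. It vanishes if $u\in\partial\mathcal C+\bar\partial\mathcal C$, because the function is then a sum of right derivatives along $\mathrm{Lie}\,H$.

**Proposition 4.3.** *With a suitable normalization of the measure for each $\sigma$, the following hold.*

1. *$O^\sigma(\nu\star\delta)=\nu(\rho)\varpi$.*
2. *$2n\,\mathrm{avg}_\sigma O^\sigma(\nu\star\mathsf L\Lambda\delta)=\theta R(c\nu)$.*
3. *There is $N\geq1$ such that each $z\in\mathfrak m^N$ admits currents $u_z^\sigma\in\mathcal C$ with $\mathrm{avg}_\sigma O^\sigma(\nu\star u^\sigma_z)=\theta R(z\nu)$ whenever $\nu(\rho)=0$.*

*Proof.* The currents $\delta$ and $\mathsf L\Lambda\delta$ correspond to measures on the orbit of $K_\infty=\prod_v U(2a_v)\times U(2b_v)$. Haar measure on $K_\infty$ pushes forward to $\prod(y_i-y_j)^2dy$, the product being over pairs of planes of the same sign.

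Use the tangent planes and the angles $\alpha=\vartheta_i\pm\vartheta_j$ from Lemma 2.2. In each tangent plane, the normal area form of one line restricts to $\sin^2\alpha$ on the other line. So $\delta$ has density
$$\prod_\alpha\sin^2\alpha=\prod(y_i-y_j)^2,$$
the product now being over pairs of opposite sign. Its push-forward is a positive multiple of $\varpi$. Comparing moments proves (1).

The operator $\mathsf L\Lambda$ replaces the normal form of one tangent plane by the Kähler form of that plane, which restricts to $1$. The terms involving two different planes restrict to zero, for reasons of degree. The density is thus multiplied by $\sum_\alpha\sin^{-2}\alpha$.

Symmetrizing in the roots turns this sum into $\sum_v\frac{2a_vb_v}{n(n-1)}\mathcal V_v$. Its average over $\sigma$ is $\theta\mathcal V/2n$. So the left side of (2) has moments $\theta\,\nu(\lambda+\rho)v_\lambda$. By Proposition 4.2 and the equality $v_0=\dot c$, so does the right side.

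For (3), view $\mathcal C$ as the relative Lie algebra complex of a $(\mathfrak g,K_\infty)$-module $\mathcal E$ of distributions on $H(\mathbb R)\backslash G(\mathbb R)$. Its $\bar\partial$-cohomology in bidegree $(i,j)$ is
$$\mathrm{Hom}_{K_\infty}\big(H^i(\mathfrak p^-,\mathbb C),\,H^j(\mathfrak p^-,\mathcal E)\big).$$
By Casselman–Osborne [CO], $\mathcal Z$ acts on $\mathfrak p^-$-cohomology through the centre of $U(\mathfrak k)$. Hence $\mathfrak m$ kills the $\bar\partial$-cohomology of $\mathcal C$, and likewise its $\partial$-cohomology.

After inverting any element of $\mathfrak m$, we have a bounded double complex with exact rows and columns. In such a complex, a closed element of pure type $(i,j)$ is $\partial\bar\partial$-exact, by induction on $j$. So for large $N$ and $z\in\mathfrak m^N$, we can write $z\delta=dd^c\gamma_z$ with $\gamma_z\in\mathcal C$.

The Kähler identities give $\Lambda dd^c\gamma_z=-\frac1{4\pi}\square\gamma_z$ modulo $\partial\mathcal C+\bar\partial\mathcal C$. Thus $u_z^\sigma=\frac n{2\pi}\mathsf L\gamma_z$ satisfies $c\,u^\sigma_z=2n\,z\,\mathsf L\Lambda\delta$ modulo the same space. For $\lambda\neq0$, the moments in (3) now agree by the computation for (2). For $\lambda=0$, both vanish. ∎

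# Part 3. Local-to-global

## 5. Geometric expansion

### 5.1. Unfolding

For irreducible $Q$ and a sufficiently large finite set $\Sigma$, put
$$w(Q,f)=L^\Sigma(1,\eta_Q)\prod_{v\in\Sigma}O_v(Q,f_v).$$
Let $[u]$ be the current on $X_\sigma$ obtained by summing the translates of $u\in\mathcal C$, so that $[\delta]=\delta_Z$. For elliptic $f$ and $\nu\in\mathcal P$,
$$\int_{fZ_\sigma}\nu\,[u]=C\sum_Qw(Q,f)\,O^\sigma(\nu\star u)(Q). \tag{5.1}$$

Indeed, the left side unfolds to a finite sum of adelic orbital integrals, weighted by covolumes of the tori $M^1$. The quotient of the gauge forms on $G/H$ and $\mathcal A$ defines a rational gauge form on $M^1$, and this torus has Tamagawa number $2$. Lemma 2.1 turns the sum above each $Q$ into a product of local sums. This proves (5.1) with a constant $C>0$.

Take $u=\delta$ and $\nu=\beta_\varepsilon$, and let $\varepsilon\to0$ in each term. Proposition 4.3(1) gives
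$$N(Q,f)=C\,w(Q,f)\,\varpi(Q). \tag{5.2}$$
This is nonzero for suitable $Q$ and elliptic $f\ge0$. Passing to the required level changes $C$ by a rational factor independent of $\sigma$.

Since $(Z\cdot fZ)$ does not depend on $\sigma$, neither does $C$. Also $L(1,\eta_Q)\in\pi^{nr}\overline{\mathbb Q}$ for compact $Q$, by the class number formula. Comparing with one nonzero case of (5.2), we get
$$C\,L(1,\eta_Q)\,\varpi(Q)\in\overline{\mathbb Q}\quad\text{for all irreducible }Q. \tag{5.3}$$

### 5.2. The trace formula

Let $\phi$ be an algebraic datum at the finite places, supported over irreducible polynomials at some split place. For $\mu\in\mathcal N$, put $\phi_\mu=(\mu\star\kappa)\otimes\phi$. For $\operatorname{Re}s>1$, define
$$I(\mu,\phi,s)=\frac{C}{C_\infty\Gamma_{\mathbb R}(s+1)^{nr}}\int_{H'(F)\backslash H'(\mathbb A)}\ \sum_{p,\ e\ne0}\phi_\mu^\flat\big((p,e)h\big)\,\eta(\det h_1)|\det h_2|^s\,dh .$$

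Every $p$ which occurs generates, together with $p_0$, an algebra acting irreducibly on $F^{2n}$. By reduction theory, the sum over $p$ is rapidly decreasing in $h$ modulo the centre of $G'$. The bounds are controlled by Schwartz seminorms. The sum over $e$, integrated over that centre, is a mirabolic Eisenstein series.

Thus $I$ is meromorphic in $s$, and its Laurent coefficients are continuous in $\mu$. For $\mu\in\mathcal P$ it unfolds to the finite sum
$$I(\mu,\phi,s)=C\sum_Q O'_\infty(Q,\mu,s)\,L^\Sigma(s,\eta_Q)\prod_{v\in\Sigma}O'_v(Q,\phi_v,s).$$
In particular, $I$ is holomorphic at $s=1$ for all $\mu\in\mathcal N$. By Proposition 4.2 and (5.3),
$$I(\mu,\phi,1)=\mu(\rho)\,I_0(\phi),\qquad I_0(\phi)\in\overline{\mathbb Q}. \tag{5.4}$$
If $\phi$ matches $f$, then $I_0(\phi)=(Z\cdot fZ)$.

Let $\beta=b(c)\in\mathcal N$, with $b$ as in (A.1). We take the zeros of $b$ to be the nonzero eigenvalues of $-\square$ on all the $X_\sigma$. Then $b(0)=1$ and $b'(0)=0$.

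**Proposition 5.1.** *Suppose $\phi$ matches $f$. Then*
$$I'(\beta,\phi,1)\equiv\sum_QN(Q,f)\frac{L'}L(1,\eta_Q)+\theta^{-1}\mathrm{Int}_\infty(f).$$
*If $\mu\in\mathfrak m^{N+1}\mathcal M$, then $I'(\beta\mu,\phi,1)=0$.*

*Proof.* For $\mu\in\mathcal P$, the Leibniz rule and Proposition 4.2 give
$$I'(\mu,\phi,1)=\mu(\rho)\mathcal B+\mathcal R(\mu),\qquad \mathcal R(\mu)=C\sum_Qw(Q,f)R(\mu)(Q),$$
with $\mathcal B$ independent of $\mu$. The derivatives at finite places lie in $\overline{\mathbb Q}\log q_v$, and $|D|$ is a rational number. By (5.2) and (5.3),
$$\mathcal B\equiv\sum_QN(Q,f)\frac{L'}L(1,\eta_Q).$$

The functional $\mathcal R$ extends continuously to $\mathcal N$, because $I'$ does. By (5.1), Proposition 4.3(2) and continuity, all $\nu\in\mathcal N$ satisfy
$$\theta\,\mathcal R(c\nu)=2n\,\mathrm{avg}_\sigma\int_{fZ_\sigma}\nu\,\mathsf L\Lambda\delta_Z .$$

Take $\nu=(\beta-\beta_\varepsilon)/c$. On non-harmonic eigenforms it acts as $\beta_\varepsilon\square^{-1}$. On harmonic forms it acts by a scalar $O(\varepsilon^2)$. Also $\mathcal R(\beta_\varepsilon)\to0$ by Proposition 4.2, since a fixed finite set of $Q$ contributes. Now (2.2) gives $\theta\mathcal R(\beta)=\mathrm{Int}_\infty(f)$.

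Finally, let $z\in\mathfrak m^N$ and $\mu_1\in\mathfrak m\mathcal M$. By Proposition 4.3(3) and continuity,
$$\theta\,\mathcal R(z\beta\mu_1)=\mathrm{avg}_\sigma\int_{fZ_\sigma}\beta\mu_1[u_z^\sigma].$$
This vanishes, because $\beta$ kills the non-harmonic eigenforms and $\mu_1$ kills the harmonic forms. ∎

Combining this with (2.1) and Proposition 2.3, we obtain
$$\theta^{-1}h(f)\equiv I'(\beta,\phi,1)-(Z\cdot fZ)\Big(\frac{L'}L(1,\eta)+(n-1)r(\gamma_0+\log2\pi)\Big). \tag{5.5}$$

## 6. Spectral expansion

### 6.1. Factorization

We recall the results of [BF, FJ]; see also [Ma]. For a cusp form $\varphi$ in $\tau$, consider
$$\mathrm Z(s,\varphi,\Phi)=\int_{H'(F)\backslash H'(\mathbb A)}\varphi(h)\sum_{e\ne0}\Phi(eh_2)\,\eta(\det h_1)|\det h_2|^s\,dh .$$
It equals
$$L^\Sigma(\tfrac12,\tau\otimes\eta)\,L^\Sigma(s,\tau,\wedge^2\otimes\eta)\prod_{v\in\Sigma\cup\infty}\mathrm Z_v(s,W_v,\Phi_v).$$
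Here $\mathrm Z_v$ is the integral of $W_v(h)\Phi_v(e_nh_2)\eta(\det h_1)|\det h_2|^s$ over $H'$ modulo its maximal unipotent subgroup. The two blocks of $H'$ are interleaved inside $G'$. These local integrals converge near $s=1$, and are not identically zero at $s=1$.

The same integral without $\eta$ has residue at $s=1$ equal to a multiple of $\int\Phi$ times the period of $\varphi$ over $H'$. This period is therefore a nonzero constant times
$$L^\Sigma(\tfrac12,\tau)\,\mathrm{Res}_{s=1}L^\Sigma(s,\tau,\wedge^2)\prod_{v\in\Sigma\cup\infty} b_v(W_v).$$
When the leading factor is nonzero, the $b_v$ are nonzero $H'$-invariant forms. At split places, $\mathrm Z_v(1,W,\Phi)$ is then a nonzero multiple of $b_v(W)\int\Phi$.

The distribution $I$ applies $\mathrm Z$ to one variable of the automorphic kernel and the period to the other.

Let $\tau$ be cuspidal with infinitesimal character $\rho$. Being generic and unitary, each real component of $\tau$ is induced from the discrete series of weights $2,4,\dots,2n$. The contribution of $\tau$ to $I$ is $\mu(\rho)I_\tau(\phi,s)$. It vanishes unless $\tau$ is symplectic, and in that case
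$$I_\tau(\phi,s)=A(\tau)\,L^\Sigma(s,\tau,\wedge^2\otimes\eta)\,J(s)^r\prod_{v\in\Sigma}J_v(\phi_v,s). \tag{6.1}$$

The factors are as follows. Up to a nonzero constant independent of $\tau$,
$$A(\tau)=\frac{L^\Sigma(\frac12,\tau)L^\Sigma(\frac12,\tau\otimes\eta)}{L^\Sigma(1,\tau,\mathrm{Sym}^2)} .$$
Locally,
$$J_v(f'\otimes\Phi,s)=\sum_W\mathrm Z_v(s,\tau_v(f')W,\Phi)\,\overline{b_v(W)},$$
summed over an orthonormal basis. Finally, $J(s)$ is $\Gamma_{\mathbb R}(s+1)^{-n}$ times this expression for $\kappa$ at one real place. It depends only on $n$. We define
$$c_n=\frac{J'(1)}{J(1)}-(n-1)(\gamma_0+\log2\pi). \tag{6.2}$$

For finite $v$, the representation $\tau_v$ is defined over $\overline{\mathbb Q}$ [Cl]. For algebraic Whittaker functions, the local integrals are rational series in $q_v^{-s}$ with algebraic coefficients. The forms $b_v$ and the inner product are values of such series. Hence $J_v(\phi_v,s)\in\overline{\mathbb Q}(q_v^{-s})$ for algebraic $\phi_v$.

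### 6.2. Nonvanishing and rationality

**Lemma 6.1.** *There is an $f$ as in Theorem B with $(Z\cdot fZ)\ne0$, and $J(1)\ne0$. If $\tau$ is symplectic and $A(\tau)\neq0$, then $L^\Sigma(s,\tau,\wedge^2\otimes\eta)$ is finite and nonzero at $s=1$.*

*Proof.* At a split place $v_1$ of large residue characteristic, choose a supercuspidal representation with an $H'$-invariant form [HM]. Take $f_{v_1}$ from Lemma 3.2(1).

By weak approximation, choose $\gamma\in G(F)$ so that $Q_0=\chi(\gamma)$ is compact, is irreducible at another split place $v_0$, and has $O_{v_1}(Q_0,f_{v_1})\ne0$. Complete $f_{v_1}$ to an elliptic $f$ whose other components are nonnegative and positive at $\gamma$. After shrinking the support at $v_0$, only $Q_0$ contributes to (5.2). So $(Z\cdot fZ)\ne0$.

The kernel of a matching datum is cuspidal. By Lemma A.2(1) and (5.4), the finite sum $\sum_\tau I_\tau(\phi,s)$ is nonzero at $s=1$. The $L$-function in (6.1) has at most a simple pole, and $r\geq2$. Hence $J(1)\ne0$.

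The residue of $\mathrm Z(s,\varphi,\Phi)$ is proportional to $\int\Phi$. If $A(\tau)\ne0$, a pole of the $L$-function would force the same for each $\mathrm Z_v(1,\cdot,\Phi_v)$. But $\kappa$ has integral zero in $e$, so this would give $J(1)=0$. Nonvanishing at $s=1$ is Shahidi's theorem [Sh]. ∎

**Lemma 6.2.** *Let $\tau$ be symplectic with $A(\tau)\neq0$. Suppose that, at some split place, $J_v(\cdot,1)$ is nonzero on a datum supported over irreducible polynomials. Then every algebraic $\phi$ satisfies*
$$I_\tau'(\phi,1)\equiv I_\tau(\phi,1)\Big(\frac{L'}L(1,\tau,\wedge^2\otimes\eta)+r\frac{J'(1)}{J(1)}\Big).$$

*Proof.* We may take the given local datum to be algebraic. Complete it to an algebraic $\phi_1$ with $\prod_v J_v(\phi_{1,v},1)\ne0$. Isolate $\tau$ by Lemma A.2(2), using all places outside $\Sigma$. Then (5.4) shows that $I_\tau(\phi_1,1)$ is algebraic.

Hence $A(\tau)L^\Sigma(1,\tau,\wedge^2\otimes\eta)J(1)^r$ is algebraic. On differentiating (6.1), the terms involving some $J'_v$ lie in $\overline{\mathbb Q}\log q_v$. ∎

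## 7. Proofs of the main results

*Proof of Theorem A.* Let $\phi$ match $f$. Apply Lemma A.2(2), with the split places outside $S$ and the exponent $N+1$, to get $\mathbf t$ and $t$. Multiplying both by an element of $\mathbb T$, we may assume that $t$ acts on $H^*(X)$ as the stated projector.

Write $\mathbf t=t+\sum_i\mu_i\otimes t_i$ with $\mu_i\in\mathfrak m^{N+1}\mathcal M$. The isolation property gives
$$I(\beta,t't\phi,s)+\sum_iI(\beta\mu_i,t't_i\phi,s)=t'(\tau)\sum_{\tau'\in\{\tau,\,\tau\otimes\eta\}}I_{\tau'}(\phi,s).$$
By (5.4) and Proposition 5.1, the terms indexed by $i$ vanish to second order at $s=1$. The value at $s=1$ is $(Z\cdot t'fZ_\tau)$.

For $t'=1$ this value is nonzero. Both $\tau'$ have the same constant $A(\tau')$ and the same component at $v_0$, so Lemma 6.2 applies to both. They also have the same exterior square. Therefore
$$I'(\beta,t't\phi,1)\equiv(Z\cdot t'fZ_\tau)\Big(\frac{L'}L(1,\tau,\wedge^2\otimes\eta)+r\frac{J'(1)}{J(1)}\Big).$$
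Insert this into (5.5) for $t'tf$, and use (6.2). ∎

*Proof of Theorem B.* The kernel is cuspidal, so we use Lemma A.2(1) with the exponent $N+1$. For every $t\in\mathbb T$, the functions $I(\beta,t\phi,s)$ and $\sum_\tau t(\tau)I_\tau(\phi,s)$ then agree to first order at $s=1$.

Varying $t$ gives the first formula. It also shows that $(Z\cdot fZ_\tau)$ is the sum of $I_{\tau'}(\phi,1)$ over $\tau'\in\{\tau,\tau\otimes\eta\}$.

Each $\tau$ with $I_\tau\not\equiv0$ as a function of $s$ is supercuspidal at $v_1$ and has an invariant form there. By Lemma 3.2(2), Lemma 6.2 applies to it. The second formula follows from (5.5). ∎

*Proof of Proposition C.* The first assertion follows from Lemma 6.1 and Theorem B.

For any elliptic $f$, the proof of Theorem A expresses $(Z\cdot fZ_\tau)$ through (6.1). So the central values must be nonzero.

Conversely, suppose they are nonzero. Take $S$ to consist of split places. The local factors of $\tau$ and $\tau\otimes\eta$ in (6.1) then agree, so the two terms cannot cancel. At the supercuspidal place, choose $f_v$ by Lemma 3.2(2). At the other places of $S$, choose any algebraic $f_v$ with $J_v(\cdot,1)\neq0$, which is possible since $b_v\ne0$. Lemma 6.1 shows that (6.1) is nonzero at $s=1$. ∎

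# Appendix A. Multipliers

## A.1. Terminology

Infinitesimal characters of $G'(F\otimes\mathbb R)$, and of the unitary groups, are orbits of $\mathsf W=S_{2n}^r$ in $\mathbb C^{2nr}$. Let $\rho$ be that of the trivial representation.

We identify the centre $\mathcal Z$ of the enveloping algebra with the invariant polynomials. Let $\mathfrak m\subset\mathcal Z$ be the maximal ideal at $\rho$. The Casimir element is $c(\zeta)=\zeta\cdot\zeta-\rho\cdot\rho$.

We use three spaces of $\mathsf W$-invariant entire functions.

- $\mathcal M$ consists of those with polynomial growth on vertical strips.
- $\mathcal N$ is the ideal of those with rapid decay on vertical strips.
- $\mathcal P\subset\mathcal N$ is the dense subspace of Laplace transforms of compactly supported smooth functions.

Fix an even $\psi\in C_c^\infty(\mathbb R)$ with integral $1$, and put
$$\beta_\varepsilon=\int\psi(x)\cos(\varepsilon x\sqrt{-c})\,dx .$$
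This lies in $\mathcal P$, has exponential type $O(\varepsilon)$, and takes the value $1$ at $\rho$.

Let $\{x_j\}$ be a set of nonzero real numbers with polynomial counting function. For large odd $k$, put
$$b(x)=\exp(-x^{2k})\prod_j\big(1-(x/x_j)^k\big). \tag{A.1}$$
Its real zeros are exactly the $x_j$. It decays rapidly in each region $|\operatorname{Im}x|\le A(1+|x|)^{1/2}$, so $b(c)\in\mathcal N$. A zero at the origin can be added by a factor $x$.

**Lemma A.1.** *Let $\kappa$ be a distribution supported on a maximal compact subgroup, and finite under that subgroup.*

1. *There is a continuous map $\mu\mapsto\mu\star\kappa$ from $\mathcal N$ to Schwartz functions, with $\pi(\mu\star\kappa)=\mu(\pi)\pi(\kappa)$ for irreducible admissible $\pi$. If $\mu\in\mathcal P$ has type $\varepsilon$, the support lies within distance $\varepsilon$ of the compact subgroup.*
2. *If $\zeta$ is regular and $\mu\in\mathcal M$, then $\mu-\mu(\zeta)\in\mathfrak m_\zeta\mathcal M$, where $\mathfrak m_\zeta\subset\mathcal Z$ is the maximal ideal at $\zeta$. The coefficients have exponential type if $\mu$ does.*
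3. *If $U$ is a continuous eigendistribution of $\mathcal Z$ with regular infinitesimal character $\zeta$, and $\mu\in\mathcal P$, then $\langle\mu\star\kappa,U\rangle=\mu(\zeta)\langle\kappa,U\rangle$.*

*Proof.* (1) For $\mu\in\mathcal P$ and smooth compactly supported functions in place of $\kappa$, this is Arthur's multiplier theorem [Ar, III.4.2]. Approximate $\kappa$ by such functions. By the Plancherel formula, each Sobolev norm of the result is bounded by a seminorm of $\mu$ on a fixed strip, and we may pass to the limit.

For $\mu\in\mathcal N$, cut its inverse Laplace transform into shells of radius about $j$. These give functions supported within distance $j+O(1)$, whose Sobolev norms are $O(e^{-Aj})$ for every $A$. Their sum is Schwartz.

(2) Divide $\mu$, successively in each variable $x_i$, by $\prod_j(x_i-\zeta_j)$. Here $j$ runs over the coordinates at the same place. The final remainder is a polynomial. The divisors, and the remainder minus $\mu(\zeta)$, vanish on the free orbit $\mathsf W\zeta$. They therefore lie in $\mathfrak m_\zeta\mathbb C[x]$. Now average over $\mathsf W$.

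(3) Projecting onto finitely many types of the compact subgroup makes $U$ smooth. By (2), we have $\langle\mu\beta_\varepsilon\star\kappa,U\rangle=\mu(\zeta)\langle\beta_\varepsilon\star\kappa,U\rangle$. Let $\varepsilon\to0$. ∎

## A.2. Isolation

Fix a level and finitely many $K'$-types in $L^2(\mathbb R_{>0}G'(F)\backslash G'(\mathbb A))$. The construction below is that of [BLZZ]. We repeat it because we need algebraicity and a constant jet at $\rho$.

**Lemma A.2.** *Let $k\geq1$.*

1. *Some $\mu\in1+\mathfrak m^k\mathcal M$ kills all cusp forms with infinitesimal character different from $\rho$.*
2. *Let $\tau$ be cuspidal with infinitesimal character $\rho$. Let $\mathbb T'$ be the spherical Hecke algebra over $\overline{\mathbb Q}$ at almost all places, respectively at almost all split places. There are $t\in\mathbb T'$ with $t(\tau)=1$, and $\mathbf t\in t+\mathfrak m^k\mathcal M\otimes\mathbb T'$, such that $\mathbf t$ kills the orthogonal complement of $\tau$, respectively of $\tau$ and $\tau\otimes\eta$.*

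*Proof.* The spectrum decomposes by cuspidal data $(\mathsf M,\pi)$. A multiplier kills a component if it vanishes on the representations induced from all twists $\pi_x$, for $x\in\mathfrak a^*_{\mathsf M,\mathbb C}$. These have infinitesimal characters $\zeta_\pi+x$.

Let $\mathrm{pr}$ be the orthogonal projection onto $\mathfrak a^*_{\mathsf M,\mathbb C}$, and put $q(\zeta)=(\zeta-\mathrm{pr}\,\zeta)^2$. The values $q(\zeta_\pi)$ are real. They have polynomial counting function, with multiplicity [Do].

Choose $b$ as in (A.1), vanishing at those values which differ from all $q(w\rho)$. The product $\prod_{w\in\mathsf W}b(q(w\zeta))$ is nonzero at $\rho$ and kills all but finitely many components for $\mathsf M$. A remaining family whose infinitesimal characters miss $\mathsf W\rho$ is killed by an invariant polynomial which is nonzero at $\rho$. Normalize the product $\mu_0$ of all these factors by $\mu_0(\rho)=1$. Then $1-(1-\mu_0)^k$ proves (1).

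For each family still left, twist $\pi$ so that $\zeta_\pi\in\mathsf W\rho$. Its Hecke eigenvalues are then algebraic [Cl]. For $t_1\in\mathbb T'$, let $t_1(x)$ be the eigenvalue on the representation induced from $\pi_x$. The multiplier
$$\prod_{w\in\mathsf W}\big(t_1-t_1(\mathrm{pr}(w\zeta-\zeta_\pi))\big)$$
kills the family. Its value at $\zeta=\rho$ lies in $\mathbb T'$, since the projections are then rational.

We can make it nonzero on $\tau$, unless one of finitely many isobaric representations $\tau'$ has the same eigenvalues as $\tau$. When almost all places are used, this forces $\tau'=\tau$ by strong multiplicity one.

When split places are used, the base changes to $E$ agree at almost all primes of degree one over $F$. They are then isomorphic by [Ra]. Automorphic induction [AC] gives $\tau'\boxplus\tau'\eta=\tau\boxplus\tau\eta$, so $\tau'$ is $\tau$ or $\tau\otimes\eta$.

Let $\mathbf t_0$ be the product of $\mu_0$ with these multipliers, normalized to act as $1$ on $\tau$. Let $t_0\in\mathbb T'$ be its value at $\rho$. Take
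$$t=t_0^k,\qquad \mathbf t=t_0^k-(t_0-\mathbf t_0)^k .$$
Then $\mathbf t$ is a multiple of $\mathbf t_0$, and $\mathbf t-t\in\mathfrak m^k\mathcal M\otimes\mathbb T'$ by Lemma A.1(2). ∎
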